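\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Hn{\mathcal{H}^n}
\newcommand\PP{\mathcal{P}}
\newcommand\CC{\mathcal{C}}
\newcommand\BB{\mathbf{B}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\ee{\mathfrak{e}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\spt{spt}
\DeclareMathOperator\sing{sing}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\dv{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand\thethmx{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Almost Everywhere Regularity of Brakke Flows]{Almost Everywhere Regularity of Integral Brakke Flows with Arbitrary Multiplicity}
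\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\mu_t)$ be an integral Brakke flow of any dimension $n$ and any codimension in an open subset of Euclidean space. We prove that for almost every $t$, outside a closed set of zero $\Hn$-measure, $\mu_t$ is a smooth embedded submanifold with locally constant multiplicity. For time slices, this removes the unit density hypothesis from Brakke's 1978 partial regularity theorem. An example shows that the hypothesis cannot be removed from the space-time form of that theorem.

The proof uses two frequency functions. A planar frequency gives a sharp one-sided comparison of mass and tilt for integral varifolds whose mean curvature is only square integrable. This comparison controls a parabolic frequency relative to a single moving center manifold, and so gives unique continuation in the space directions.
\end{abstract}

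\maketitle
\tableofcontents

\section{Introduction}

A basic question about weak mean curvature flow is how much of it is smooth. Brakke \cite{Bra78} proved that a flow of integral varifolds is smooth almost everywhere at almost every time, provided its multiplicity is one almost everywhere; complete proofs are in \cite{KT14, Ton14}. This is the \emph{unit density hypothesis}. Brakke's existence theorem only gives integer multiplicity, and the same is true of weak limits of smooth flows. Whether the conclusion survives without the hypothesis has remained open; see \cite{Stu23} for a survey. The difficulty is that several sheets might agree on a set of positive measure and separate, or be joined by small necks, on a dense open set.

There has been progress in two directions. The first concerns flows. White's stratification \cite{Whi97} gives a static planar tangent flow at almost every point, and Liu--Workman \cite{LW26} recently proved parabolic rectifiability. Neither result describes a whole neighbourhood of a point. Kim--Tonegawa \cite{KT20} describe almost every time slice of certain flows of curves in the plane, allowing multiplicity.

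The second concerns flows which do not depend on time, that is, stationary varifolds. Brena--De~Lellis--Franceschini \cite{BDF25} proved $C^\infty$ rectifiability. Krummel--Minter--Wickramasekera \cite{KMW26} bounded the branch set in classes with an $\eps$-regularity property, by combining the planar frequency of \cite{KW23} with a single center manifold. Almost everywhere regularity of all stationary integral varifolds was then proved by OpenAI \cite{OAI26a}, followed by the sharp dimension bound \cite{OAI26b}.

These results do not apply to the slices of a flow. The mean curvature of a slice is only in $L^2$, and even bounded mean curvature allows a singular set of positive measure \cite{All72, Bra78}. Regularity of the slices therefore has to come from the evolution. In the present work we obtain it using, like \cite{KMW26}, a planar frequency and a single center manifold.

\subsection{Main results}

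Fix $n,k\geq1$, an open set $U\subset\R^{n+k}$ and an open interval $I$.

\begin{defn}
An \emph{integral Brakke flow} is a family $(\mu_t)_{t\in I}$ of Radon measures on $U$, with locally bounded mass, such that the following hold, where $d\mu:=d\mu_t\,dt$.
\begin{itemize}
\item For a.e.\ $t$, $\mu_t$ is the weight of an integral $n$-varifold, with multiplicity $\theta$ and first variation $-\mathbf H\mu_t$, and $\mathbf H\in L^2_{\rm loc}(\mu)$.
\item For all $t_1<t_2$ and $0\leq f\in C^1_c(U\times I)$,
\[
\mu_{t_2}(f)-\mu_{t_1}(f)\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_tf+\nabla f\cdot\mathbf H-f|\mathbf H|^2\big)\,d\mu_t\,dt.
\]
\end{itemize}
We write $\sing\mu_t$ for the set of points of $\spt\mu_t$ which have no neighbourhood in which $\mu_t$ is an integer multiple of the volume measure of a smooth embedded $n$-dimensional submanifold.
\end{defn}

\begin{thmx}\label{thm:A}
For every integral Brakke flow, $\Hn(\sing\mu_t)=0$ for a.e.\ $t\in I$.
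\end{thmx}

This follows from a pointwise criterion, the parabolic form of \cite[Conjecture 1.3]{BDD25}.

\begin{thmx}\label{thm:B}
Suppose that one tangent flow at $(X_0,t_0)$ is a static plane with multiplicity $Q\geq1$, and that
\[
\mu\big(\{\theta\neq Q\}\cap\{|X-X_0|<r,\ |t-t_0|<r^2\}\big)=o(r^{n+2})\qquad\text{as }r\downarrow0.
\]
Then near $X_0$ we have $\mu_{t_0}=Q\Hn\llcorner\Sigma$ for a smooth embedded submanifold $\Sigma$.
\end{thmx}

With unit density, Brakke's theorem gives smoothness in a neighbourhood in space and time. In general this is false.

\begin{thmx}\label{thm:C}
For all $n,k\geq1$ there are an integral Brakke flow in an open slab and a set $K\subset\R$ of positive measure with the following property. For every $t\in K$ we have $\mu_t\neq0$, and $\spt\mu$ is not an $(n+1)$-dimensional manifold near any point of $\spt\mu_t\times\{t\}$.
\end{thmx}

\begin{remark}
The example is local. We do not decide whether space-time regularity holds almost everywhere for flows in all of $\R^{n+k}$. For flows independent of time, Theorems \ref{thm:A} and \ref{thm:B} are due to \cite{OAI26a}. We use no result of that paper.
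\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:A}, given Theorem \ref{thm:B}]
Area ratios are locally bounded, so $\mu$ is absolutely continuous with respect to the $(n+2)$-dimensional parabolic Hausdorff measure. By \cite{Whi97}, the points of $\spt\mu$ at which no tangent flow is a static plane have parabolic dimension at most $n+1$. Thus $\mu$-a.e.\ point has a static planar tangent flow. Its slice at time zero is a blow-up of $\mu_t$, so its multiplicity is $\theta$ at $\mu$-a.e.\ point. The second hypothesis of Theorem \ref{thm:B} holds at $\mu$-a.e.\ point of $\{\theta=Q\}$, by the density theorem \cite[2.10.19(4)]{Fed69}. Hence $\mu_t(\sing\mu_t)=0$ for a.e.\ $t$.

For all but countably many $t$ we have $\mu_{t'}\to\mu_t$ as $t'\uparrow t$. Let $E\subset\spt\mu_t$ be compact. Gaussian densities are at least one on $E$, so the monotonicity formula gives $\mu_{t-r^2}(\BB_{Cr}(X))\geq cr^n$ for $X\in E$ and small $r$. Covering $E$ and letting $r\downarrow0$ gives $\Hn(E)\leq C\mu_t(E)$.
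\end{proof}

\subsection{Overview of the proof}

Near a plane of multiplicity $Q$, let $m$ be the projected mass minus $Q$ times Lebesgue measure, and let $e$ be the projected tilt. The main error in the derivative of the planar frequency (the term $\mathrm{error}_2$ in \cite[Section 3]{KMW26}) is the \emph{signed excess} $\sigma=2m-e$. In \cite{KMW26} it is of higher order because the varifold is a graph of small slope. When there are necks, $\sigma$ can be as large as $e$. However, only an upper bound for it is needed.

We first prove such a bound for varifolds with mean curvature in $L^2$. If it failed, the maximum principle would give many points at which the excess of mass dominates the accumulated radial tilt. A stratification shows that, at most scales, the varifold is almost invariant along an $(n-2)$-plane near these points. There the planar frequency relative to a finite union of parallel planes is almost monotone. This forces the tilt to grow faster than the height permits.

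We then build one moving center manifold, which has infinite order contact with the flow at the given point. It fails to move by mean curvature only by an amount much smaller than its distance from the flow. The frequency relative to it is used in integrated form, as a Carleman inequality. The gain in the signed excess is only logarithmic, so one application does not show that the height vanishes. It does improve the height on a thinner cylinder, and iterating this gives Theorem \ref{thm:B}.

Several ideas come from earlier work besides \cite{KMW26}. The one-sided estimate for $\sigma$ is due to \cite{OAI26a}, where it is proved for stationary varifolds, with a better rate. That paper also selects points by a potential, measures distance to finitely many heights, and glues a center manifold in the sense of \cite{Alm00} from exact solutions with a stopping rule. Its proof is an induction on $Q$ which separates the varifold into stationary pieces. Here Lemma \ref{lem:pair} and Steps 4--7 of Section \ref{sec:planar} replace that induction. Approximation by exact solutions is from \cite{BDF25}. The counting in Step 7 follows \cite{CN13}, and the use of Allard's constancy lemma along a spine follows \cite{LR02}. Our Carleman weight is modelled on those for linear parabolic equations \cite{Poo96, EFV06}.

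\textbf{Organisation of paper:} Section \ref{sec:prelim} contains the variational identities and local estimates. Section \ref{sec:planar} bounds the signed excess. Section \ref{sec:cm} constructs the center manifold and proves Theorem \ref{thm:B}. Appendix \ref{app} proves Theorem \ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

We assume $n\geq2$; the case $n=1$ follows by taking the product with a line. Balls in $\R^{n+k}$ and $\R^n$ are written $\BB_r$ and $B_r$. On $\R^n\times\R$ we use $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$, with balls $\PP_r(P)$.

We use the following standard facts. The mean curvature of an integral varifold is perpendicular to it \cite[5.8]{Bra78}. By Huisken's monotonicity formula, an integral Brakke flow has locally bounded area ratios and Gaussian density at least one on $\spt\mu$; in particular supports converge when flows do \cite{Whi97, Eck04}. All varifolds below satisfy $\mu(\BB_r(X))\leq\Lambda_0r^n$, and constants may depend on $n,k,Q,\Lambda_0$.

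We also need Allard's strong constancy lemma \cite{All86}, in the following form.

\begin{lemma}\label{lem:allard}
Let $u_j\geq0$ be measures of bounded mass on a ball in $\R^d$. Suppose $Du_j=\dv X_j+f_j$, where $X_j,f_j$ are measures with $\|X_j\|\to0$ and $\sup\|f_j\|<\infty$. Then a subsequence converges locally in total variation to an integrable function, which is constant if $\|f_j\|\to0$.
\end{lemma}

\begin{proof}
Cut off, and mollify at scales tending to zero. Then $u_j=TX_j+K*f_j$, where $T$ is a Calder\'on--Zygmund operator and $K$ is the gradient of the Newtonian kernel. Along a subsequence $K*f_j$ converges in $L^1_{\rm loc}$, to a limit independent of the mollification. Next, $TX_j\to0$ in measure and as distributions, and $(TX_j)^-\leq|K*f_j|$. Hence $TX_j\to0$ in $L^1_{\rm loc}$. The mollification scales were arbitrarily small, so the claim follows.
\end{proof}

\subsection{Variational identities in normal coordinates}

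A \emph{$\kappa$-chart} is a map $\Phi(x,z)=\Psi(x)+z^a\mathbf n_a(x)$ on $B_{16}\times B^k_1$ with $\|\Phi-\mathrm{id}\|_{C^4}\leq\kappa$, where $(\mathbf n_a)$ is an orthonormal normal frame of $M=\Psi(B_{16})$. We always take $\kappa$ small. For flows, $\Phi$ also depends on $|t|<16^2$, and the norm includes time derivatives. We then write $F$ for the normal velocity of $M_t$ minus its mean curvature.

We regard $x,z$ as functions on the image of $\Phi$, and write $\pi$ for the map $x$ and $C_r(x)=\pi^{-1}(B_r(x))$. The symbol $\nabla$ is the Euclidean gradient, while $D$, $\dv_x$ and $\partial_t$ act in the coordinates. Let $\partial_i=\partial\Phi/\partial x^i$, let $T$ be the span of these vectors, and let $g_{ij}(x)$ be the metric of $M$. With $S$ the tangent plane of the varifold, put
\begin{gather*}
w=\det(\partial_i\cdot\partial_j)^{-1/2},\qquad\nu=w\mu,\qquad\xi^a=S\nabla z^a,\qquad Y_i=S^\perp\partial_i,\qquad Y(v)=v^iY_i,\\
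\bu=\mathbf H-S^\perp\nabla\log w,\qquad\bv=\mathbf H-S^\perp\partial_t\Phi.
\end{gather*}
The numbers $|\xi|$, $|Y|$ and $|S-T|$ are comparable, and $\xi^a_i:=\xi^a\cdot\partial_i=-\nabla z^a\cdot Y_i$. On $M$, the normal part of $\nabla\log w$ is the mean curvature of $M$. Therefore
\begin{equation}\label{E:alg}
\begin{gathered}
\nabla x^j=g^{jl}\partial_l+O(|z|),\qquad g^{ij}Y_i\cdot Y_j=(1+O(|z|))|\xi|^2,\\
|\bv-\bu|\leq C(|z|+|\xi|+|F|).
\end{gathered}
\end{equation}

\begin{lemma}
For compactly supported $C^1$ functions $\psi^i,v^a$ of $(x,z)$,
\begin{align}
\int\big(\dv_x\psi-\nabla\psi^i\cdot Y_i+\bu\cdot Y(\psi)\big)\,d\nu&=O\Big(\int|\psi||\xi|(|\xi|+|z|)\,d\nu\Big),\label{E:inner}\\
\int\big(\nabla v^a\cdot\xi^a+v^a\nabla z^a\cdot\bu\big)\,d\nu&=O\Big(\int|v|(|\xi|+|z|)\,d\nu\Big).\label{E:outer}
\end{align}
For a Brakke flow there is a measure $\mathcal D\geq0$ such that, for compactly supported $\zeta(x,z,t)$,
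\begin{equation}\label{E:brakke}
\int\big(\partial_t\zeta+(\nabla\zeta-\zeta\bu)\cdot\bv\big)\,d\nu=\int\zeta\,d\mathcal D+O\Big(\int|\zeta||\xi|(|\xi|+|z|)\,d\nu\Big).
\end{equation}
Finally, let $\square_S$ be the time derivative at fixed $X$ minus $\mathrm{tr}_S\nabla^2$. For every $n$-plane $S$,
\begin{equation}\label{E:sub}
\square_S|z|^2\leq-|\xi|^2+C(|z|^2+|F|^2).
\end{equation}
\end{lemma}

\begin{proof}
The first variation formula reads $\int(\dv_SW+W\cdot\nabla\log w+W\cdot\bu)\,d\nu=0$. If $W$ is a partial derivative of $\Phi$, then $\dv_SW$ is half the trace over $S$ of the same derivative of the Gram matrix of $\Phi$. For $S=T$ this is minus that derivative of $\log w$. The mixed entries $\partial_i\cdot\mathbf n_a$ of the Gram matrix are $O(|z|)$, as are their derivatives in $x$ and $t$. Hence
\[
\dv_SW-\dv_TW=O(|\xi|^2+|z||\xi|)\qquad\text{for }W=\partial_i\text{ and }W=\partial_t\Phi.
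\]
Taking $W=\psi^i\partial_i$ gives \eqref{E:inner}. The function $\dv_S\nabla z^a+\nabla z^a\cdot\nabla\log w$ vanishes when $z=0$ and $S=T$, so $W=v^a\nabla z^a$ gives \eqref{E:outer}. For the same reason $\square_Sz^a=O(|z|+|\xi|+|F|)$, which gives \eqref{E:sub}. The defect in Brakke's inequality is a non-negative distribution, hence a measure; let $\mathcal D$ be $w$ times this measure. For \eqref{E:brakke}, take $f=w\zeta$ in Brakke's inequality and add the first variation formula for the field $f\partial_t\Phi$.
\end{proof}

\subsection{Local estimates}

Define measures on the base by
\[
m=\pi_\#\nu-Q\,dx,\qquad e=\pi_\#(|\xi|^2\nu),\qquad\sigma=2m-e.
\]
For flows, the same letters denote their integrals in time. Fix a smooth non-increasing $\phi$ with $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$. For a function $f$ on $\R^k$ set
\[
a_f(x_0,r)=\frac{\int\phi(|x-x_0|/r)f(z)\,d\nu}{\int\phi(|x|/r)\,dx}.
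\]
Our standing hypothesis, for a small $h>0$, is
\begin{equation}\label{E:hyp}
|z|\leq h\ \text{ on the support},\qquad|a_1(0,1)-Q|\leq\tfrac14.
\end{equation}
Then $\nu(C_r(x))\leq Cr^n$ for $r\geq h$. The derivatives of the kernel of $a_f$ are divergences, so \eqref{E:inner} gives
\begin{equation}\label{E:avg}
r|\partial_ra_f|+r|D_{x_0}a_f|\leq Cr^{-n}\int_{C_r(x_0)}|\xi|\big(r|Df|+|f|(|\xi|+h+r|\bu|)\big)\,d\nu.
\end{equation}
Taking $v=\zeta(x)^2z$ in \eqref{E:outer} gives
\begin{equation}\label{E:cacc}
\int\zeta^2\,de\leq C\int\big(h^2(\zeta^2+|D\zeta|^2)+h\zeta^2|\bu|\big)\,d\nu.
\end{equation}

\begin{lemma}\label{lem:count}
Assume \eqref{E:hyp}. If $r\geq h$, $B_{2r}(x_0)\subset B_{16}$ and $|a_1(x_0,r)-Q|\leq\frac12$, then
\begin{equation}\label{E:count}
|\sigma|(B_r(x_0))\leq C\int_{C_{2r}(x_0)}\big(|\xi|^4+\kappa h|\xi|+r|\xi||\bu|\big)\,d\nu.
\end{equation}
Moreover, for $1\leq r<r+d\leq16$,
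\begin{equation}\label{E:mass}
|m|(B_r)\leq Cd^{-n-2}\Big(h^2+\int_{C_{r+d}}(|\xi|^2+|\xi||\bu|)\,d\nu\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $N(x)$ be the sum of $\theta$ over $\pi^{-1}(x)$, and let $J$ be the Jacobian of $\pi$ on $S$. Then $N\,dx=\pi_\#(J\mu)$ and
\[
J/w=1-\tfrac12|\xi|^2+O(|\xi|^4+\kappa h|\xi|).
\]
So it suffices to bound $\int_{B_r(x_0)}|N-Q|$ by $C\mathcal E(x_0,r)$, where $\mathcal E(x,s)=\int_{C_{2s}(x)}(|\xi|^4+s|\xi||\bu|)\,d\nu$.

Suppose that $\int_{B_{2s}(x)}N\leq Cs^n$ and that $s^{-n}\mathcal E(x,s)$ is small. Then $\nu(C_{2s}(x))\leq Cs^n$, and $\pi_\#\nu$ is close to $N\,dx$. By \eqref{E:inner} and Lemma \ref{lem:allard}, $N$ is close in mean on $B_{3s/2}(x)$ to a constant, and hence to an integer.

We may assume that $r^{-n}\mathcal E(x_0,r)$ is small, as otherwise the bound is trivial. Then $N$ is close in mean to $Q$ on $B_{3r/2}(x_0)$. For a.e.\ $x\in B_r(x_0)$ with $N(x)\neq Q$, let $s\leq r/2$ be the largest radius for which the mean of $|N-Q|$ on $B_s(x)$ equals $\frac14$. Then $s<r/20$. On $B_s(x)$ the function $N$ is not close to any integer, so $\mathcal E(x,s)\geq cs^n\geq c\int_{B_{10s}(x)}|N-Q|$. Vitali's lemma for the balls $B_{2s}(x)$ proves \eqref{E:count}.

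Estimate \eqref{E:mass} is trivial unless the bracket is at most $cd^{n+2}$. In that case $d\geq2h$, and \eqref{E:avg} gives $|a_1(x,d/2)-Q|\leq\frac12$ on $B_r$. Now sum \eqref{E:count} over a cover.
\end{proof}

The next lemma extends Brakke's ``popping soap film'' estimate \cite[6.6]{Bra78} to multiplicity $Q$.

\begin{lemma}\label{lem:flow}
Suppose a Brakke flow satisfies \eqref{E:hyp} at all times, and $|F|\leq h$. Then:
\begin{enumerate}
\item[(a)] the measures $(|\bu|^2+|\xi|^2)\nu$, $\mathcal D$ and $|m|$ have mass at most $Ch^2$ over $\PP_8$;
\item[(b)] $|m_t(\zeta)|\leq Ch^2\|\zeta\|_{C^1}$ for every $|t|<49$ and $0\leq\zeta\in C^1_c(B_8)$;
\item[(c)] on the support over $\PP_1$ we have $|z|^2\leq C\int_{\pi^{-1}(\PP_4)}|z|^2\,d\nu+C\sup_{\PP_4}|F|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{E:brakke} with $\zeta(x,t)^2$. Since $|S^\perp\nabla\zeta|\leq C|D\zeta|(|\xi|+h)$, we get
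\[
\int\zeta^2\,d\mathcal D+\int\zeta^2|\bu|^2\,d\nu\leq C\int|\partial_t\zeta^2|\,d|m|+C\int(\zeta^2+|D\zeta|^2)(|\xi|^2+h^2)\,d\nu.
\]
Let $\mathcal U(r)$ be the integral of $|\bu|^2$ over $\PP_r$. By \eqref{E:cacc}, \eqref{E:mass} and Young's inequality,
\[
\mathcal U(r)\leq\tfrac12\,\mathcal U(r+d)+Cd^{-C}h^2\qquad(8\leq r<r+d\leq15).
\]
The usual iteration gives $\mathcal U(12)\leq Ch^2$, and (a) follows.

By (a) and \eqref{E:brakke}, the function $t\mapsto m_t(\zeta)$ has mean and essential variation $O(h^2\|\zeta\|_{C^1})$. By Brakke's inequality, each of its values lies between its one-sided essential limits. This proves (b).

For (c), let $\zeta=1$ on $\PP_2$, with support in $\PP_4$. By \eqref{E:sub}, $\square_S(e^{-Ct}\zeta^2|z|^2)\leq C|z|^2\mathbf 1_{\PP_4\setminus\PP_2}+C\zeta^2|F|^2$. Apply Huisken's formula with this function as weight. The backward heat kernel centred over $\PP_1$ is bounded over $\PP_4\setminus\PP_2$.
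\end{proof}

\section{Planar Frequency and the Signed Excess}\label{sec:planar}

This section concerns a single integral varifold. Constants may also depend on $p$.

\begin{theorem}[Signed Excess]\label{thm:signed}
Fix $p\geq1$. Assume \eqref{E:hyp} in a $\kappa$-chart, and assume $\int_{C_8}|\bu|^2\,d\nu\leq h^2$. Put $L=\log(1/h)$. If $\zeta\geq0$ is $1$-Lipschitz and supported in $B_1$, then
\[
\int\zeta\,d\sigma\leq C(\kappa+L^{-p})h^2.
\]
\end{theorem}

By \eqref{E:cacc} and \eqref{E:mass}, the measure $\omega=|m|+e+\pi_\#(|\bu|^2\nu)$ satisfies $\omega(B_6)\leq Ch^2$. We may therefore assume that $h$ is as small as we wish.

\subsection{A non-concentration estimate}

Call $X$ \emph{$\rho$-dense} if $\theta(X)\geq1$ and
\[
\int_{\BB_r(X)}|\bu|^2\,d\nu\leq h^{-1}\nu(\BB_r(X))\qquad\text{for all }r\leq\rho.
\]
At such a point, the monotonicity formula \cite[5.1]{All72} gives $\nu(\BB_r(X))\geq cr^n$ for $r\leq\min\{\rho,\sqrt h\}$. By Besicovitch's theorem, the points of a set which are not $\rho$-dense have measure at most $Ch\int|\bu|^2\,d\nu$, the integral being over its $\rho$-neighbourhood.

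The following lemma compares pairs of sheets. It is related to the energy non-concentration estimate used in \cite[Appendix A]{KMW26}.

\begin{lemma}\label{lem:pair}
Let $\lambda\geq h^{1/4}$ be small, $B_{3r}(x_0)\subset B_8$ and $\ell\leq\min\{r/10,\sqrt h\}$. Suppose $\nu(C_\ell(x))\leq C\ell^n$ for $x\in B_{2r}(x_0)$. Let $\mathcal G$ be the set of $4\ell$-dense $X\in C_r(x_0)$ with $|\xi(X)|\geq\lambda$ and $\int_{\BB_{4\ell}(X)}|\xi|^2\,d\nu\leq\lambda^{4n}\ell^n$. Then
\[
\int_{\mathcal G}|\xi|^2\,d\nu\leq C\lambda\int_{C_{2r}(x_0)}\Big(|\xi|^2+\Big(h+\frac\ell r\Big)|\xi|+\ell|\bu|+\ell h\Big)\,d\nu.
\]
\end{lemma}

\begin{proof}
Write $\mathcal E$ for the right-hand side, and put $\delta=\lambda\ell$. Primes refer to a second point $X'$.

Let $X\in\mathcal G$, and let $f$ be a cut-off between $B^k_\delta(z)$ and $B^k_{2\delta}(z)$. Then $a_f(x,\delta)\geq c$. By \eqref{E:avg},
\[
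|a_f(x,\ell/2)-a_f(x,\delta)|\leq C\delta^{-n}\int_{\BB_{4\ell}(X)}|\xi|(1+\delta|\bu|)\,d\nu\leq C\lambda^n.
\]
Together with Chebyshev's inequality, this gives
\begin{equation}\label{E:partner}
\nu\{X':|x'-x|\leq\ell/2,\ |z'-z|\leq2\delta,\ |\xi'|\leq\lambda/2\}\geq c\ell^n.
\end{equation}

Let $\Gamma(z)=\Gamma_\delta(z)=\delta(\delta^2+|z|^2)^{1/2}$. Then $|D\Gamma|\leq\delta$, $0\leq D^2\Gamma\leq1$, and $D^2\Gamma\geq c$ for $|z|\leq2\delta$. Let $\chi$ be a cut-off between $B_{3r/2}(x_0)$ and $B_{2r}(x_0)$, and put $K=\chi(x)\chi(x')\ell^{-n}\phi(|x-x'|/\ell)$. Below, the derivatives $\Gamma_a,\Gamma_{ab}$ are evaluated at $z-z'$.

Apply \eqref{E:outer} in $X$ with $v^a=K\Gamma_a$, and \eqref{E:inner} in $X'$ with $\psi^j=K\Gamma_ag^{ij}(x)\xi_i^a$. Integrate each in the other variable and add. The terms containing derivatives of $K$ combine into $(D_x+D_{x'})K=O(r^{-1}\ell^{-n})$. By the mass bound at scale $\ell$,
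\[
\iint K\Gamma_{ab}\big(\xi^a\cdot\xi^b-g^{ij}\xi^a_i\xi'^b_j\big)\,d\nu\,d\nu'\leq C\mathcal E.
\]
Here $g^{ij}\xi_i^a\xi'^b_j=T\xi^a\cdot T'\xi'^b+O((\ell+h)|\xi||\xi'|)$. After symmetrising in $X$ and $X'$, the integrand becomes $K/2$ times the sum of the form $D^2\Gamma$ evaluated on $T\xi-T'\xi'$, on $T^\perp\xi$ and on $T'^\perp\xi'$. This is non-negative. For $X\in\mathcal G$ and $X'$ as in \eqref{E:partner}, it is at least $c\ell^{-n}|\xi|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:signed}}

We call a quantity \emph{negligible} if it is $O(L^{-j}h^2)$ for every $j$.

\textbf{Step 1: Two exceptional sets.} Put $r_1=hL^{np}$. Let $E_1$ be the set of $x\in B_1$ such that $\omega(B_r(x))\geq L^{np}h^2r^{n-2}$ for some $r\in[r_1,1]$. Take $r$ within a factor $2$ of the largest such radius. Then $r\leq L^{-p}$, and the reverse inequality holds at radii $5r$ and $20r$. In particular $|m|(B_{5r}(x))\ll r^n$, so \eqref{E:count} applies. With \eqref{E:cacc} it gives
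\[
|\sigma|(B_{5r}(x))\leq Ch^2r^{n-2}+Cr^2\omega(B_{20r}(x))\leq CL^{-p}\omega(B_r(x)).
\]
By Vitali's lemma, $|\sigma|(E_1)\leq CL^{-p}h^2$.

Let $E_2$ be the set of $x\in B_1\setminus E_1$ with $e(B_{3r_1}(x))\leq L^{-4np}h^n$. Cover $E_2$ by balls $B_{r_1}(x)$, $x\in E_2$, whose doubles have bounded overlap, and apply \eqref{E:count} to each. To bound the integral of $|\xi|^4$, use Lemma \ref{lem:pair} with $\lambda=L^{-p}$, $\ell=h$ and $r=2$. Every point of $C_{2r_1}(x)$ lies in $\mathcal G$, or has $|\xi|<\lambda$, or is not $4h$-dense. Hence
\begin{equation}\label{E:exc}
|\sigma|(E_1\cup E_2)\leq C(\kappa+L^{-p})h^2.
\end{equation}

\textbf{Step 2: The planar quantities.} Write $\zeta=\sum\zeta_i$, where $0\leq\zeta_i\leq1$ and $|D\zeta_i|\leq Ch^{-1/4}$. We take $\zeta_i$ supported in a ball $B^i$ of radius $h^{1/4}$, with the balls $2B^i$ having bounded overlap. By \eqref{E:exc} it suffices to prove
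\begin{equation}\label{E:goal}
\int\zeta_i\,d\sigma\leq\int_{E_1\cup E_2}\zeta_i\,d|\sigma|+CL^{-p}\omega(2B^i).
\end{equation}
Fix $i$. Make a linear change of $x$, close to the identity, so that $g_{jl}=\delta_{jl}+O(h^{1/4})$ on $2B^i$. This multiplies all our measures by the same constant. Put
\[
q=3np(n+2),\qquad\rho_0=he^{(\log L)^2},\qquad\ee=|m|+e+\pi_\#\big((h^{1/2}|\bu|^2+h^{3/2})\nu\big).
\]
For a centre $x_0$, write $r=|x-x_0|$ and define
\begin{align*}
A(\rho)&=2\rho^{2-n}\int\phi(r/\rho)\,dm,&G(\rho)&=-\rho^{1-n}\int r^{-1}\phi'(r/\rho)|Y(x-x_0)|^2\,d\nu,\\
D(\rho)&=\rho^{2-n}\int\phi(r/\rho)\,de,&\beta_\rho&=z_\#\big(-\rho^{1-n}r^{-1}\phi'(r/\rho)\,\nu\big).
\end{align*}
Thus $\beta_\rho$ is a measure on $\R^k$, and $D/\int|z|^2\,d\beta_\rho$ is essentially the planar frequency. A dot denotes $\rho\,\partial_\rho$. For $\rho\leq\sqrt h$, \eqref{E:inner} with $\psi=\phi(r/\rho)(x-x_0)$ gives
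\begin{equation}\label{E:Adot}
\dot A=2(A-D)+2G+O\big(h^{1/4}\rho^{2-n}\ee(B_\rho(x_0))\big).
\end{equation}
Now suppose that
\begin{equation}\label{E:morrey}
\omega(B_\rho(x_0))\leq L^qh^2\rho^{n-2}\qquad(h\leq\rho\leq\sqrt h).
\end{equation}
This holds if $x_0$ is within $2h$ of $B_1\setminus E_1$. For these $\rho$, the error in \eqref{E:Adot} is negligible, and so is $\rho^{2-n}(\ee-|m|-e)(B_\rho(x_0))$. If $|v(z)|\leq L^Ch$ on the support, then \eqref{E:outer} with $\phi(r/\rho)v(z)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{E:flux}
\rho^{2-n}\int\phi(r/\rho)\,\partial_bv^a\,\xi^a\cdot\xi^b\,d\nu\leq\Big(G\int|v|^2\,d\beta_\rho\Big)^{1/2}+\text{negligible}.
\end{equation}
Let $d$ be the distance to a finite subset of $\{|z|\leq h\}$, and put $H=\int d^2\,d\beta_\rho$. The kernel $k_\rho$ of $\beta_\rho$ satisfies $\dot k_\rho=-\dv((x-x_0)k_\rho)$. So \eqref{E:inner}, applied after smoothing $d^2$, gives
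\begin{equation}\label{E:Hdot}
\dot H\leq2\sqrt{HG}+\text{negligible}.
\end{equation}

\textbf{Step 3: Reduction to a contact set.} Let $\CC$ be the set of $x_0$ within $h$ of $B^i$ which satisfy \eqref{E:morrey} and
\begin{equation}\label{E:contact}
A(\rho)\geq R(\rho):=L^{-q}h^2+2\int_{\rho_0}^\rho G(t)\,\frac{dt}t\qquad(\rho_0\leq\rho\leq\sqrt h).
\end{equation}
On $\CC$ we have $L^{-q}h^2\leq R\leq2L^qh^2$. Let $B_h(\CC)$ be the $h$-neighbourhood of $\CC$. Put
\[
E=E_1\cup E_2\cup\{\zeta_i\leq h^{1/8}\}\cup B_h(\CC),\qquad\sigma'=\zeta_i(\sigma-\sigma^+\llcorner E).
\]
We claim that $\sigma'(\R^n)\leq0$. Suppose not. Let $\varrho$ be a radial mollifier supported in $B_h$. On a large flat torus solve $-\Delta u=\sigma'*\varrho-c$, where $c>0$ is the mean of $\sigma'*\varrho$. Let $x_0$ be a maximum point of $u$. Then $\sigma'*\varrho(x_0)>0$, so some $x_*\notin E$ lies in $B_h(x_0)$. The spherical means of $u$ about $x_0$ are at most $u(x_0)$, and $\sigma'\leq\zeta_i\sigma$. Hence
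\[
\int_0^\rho t^{1-n}\int\phi(|x-x_0|/t)\,\big((\zeta_i\sigma)*\varrho\big)\,dx\,dt\geq0\qquad(\rho\leq\sqrt h).
\]
On the relevant ball, $\zeta_i/\zeta_i(x_*)=1+O(h^{1/8})$. Let a bar denote the average over centres $x_1$ with weight $\varrho(x_1-x_0)$. We have shown that $\int_0^\rho(\bar A-\bar D)\,dt/t\geq-\text{negligible}$. Mollified measures have bounded density, so $\bar A(0+)=0$. Integrating \eqref{E:Adot} gives
\[
\bar A(\rho)\geq2\int_0^\rho\bar G\,\frac{dt}t-\text{negligible}.
\]
Since $x_*\notin E_2$, every centre $x_1$ has $D(t)\geq cL^{-q/3}h^2$ for $t\in[20r_1,40r_1]$. By \eqref{E:flux} with $v=z$, it has $G(t)\geq cL^{-2q/3}h^2$ there. For $\rho\geq\rho_0$, the quantities $\bar A,\bar G$ differ from $A,G$ at $x_0$ by $O(L^qh^3/\rho)$, which is negligible. Thus $x_0\in\CC$, contradicting $x_*\notin E$.

This proves the claim. To obtain \eqref{E:goal} it remains to show that
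\begin{equation}\label{E:goal2}
|\sigma|(B_h(\CC))\leq L^{-p}\omega(2B^i).
\end{equation}

\textbf{Step 4: Flat scales.} We will fix, in this order, $\eta$ small (Step 6), $\Lambda\geq800$ and $\Lambda'$ large (Step 7), and $\eta'$ small. Constants $C,c$ do not depend on these. We write $o(1)$ for a quantity which is as small as we wish once $\eta'$ and $h$ are small. Put $\rho_j=\Lambda^j\rho_0$; we only use $j\leq\sqrt L+1$.

An index $j\geq2$ is \emph{quiet} at $x_0\in\CC$ if $\eta'\rho_j\geq\rho_0$ and
\[
R(\rho_j/\eta')\leq(1+\eta')R(\eta'\rho_j),\qquad\ee(B_{400\rho_j}(x_0))\leq\Lambda'\ee(B_{\rho_{j-1}/2}(x_0)).
\]
It is \emph{flat} at $x_0$ if, in addition, the points of $\CC\cap B_{\rho_j}(x_0)$ at which $j$ is quiet do not all lie within $\rho_{j-1}$ of one affine $(n-3)$-plane. For $n=2$, every quiet index is flat.

Let $j$ be flat at $x_0$, which we take to be $0$, and put $\mathsf E=A(\rho_j)$. We claim that there is an $(n-2)$-plane $\Pi$ such that, with $Y_\Pi$ the restriction of $Y$ to $\Pi$,
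\begin{gather}
|\sigma|(B_{100\rho_j})+\int_{C_{100\rho_j}}|Y_\Pi|^2\,d\nu=o(1)\,\mathsf E\rho_{j-1}^{n-2},\label{E:flat1}\\
A(\rho),D(\rho)=(1+o(1))\mathsf E,\qquad c\,\mathsf E\leq\rho^{2-n}\ee(B_\rho)\leq C\mathsf E\qquad(\rho_{j-1}\leq\rho\leq50\rho_j).\label{E:flat2}
\end{gather}

Write $\ee_0=\ee(B_{400\rho_j})$. Choose points $x_1,\dots,x_{n-2}\in\CC\cap B_{\rho_j}$ at which $j$ is quiet, each at distance at least $\rho_{j-1}$ from the span of the previous ones. Let $\Pi$ be their span. For $0\leq l\leq n-2$, \eqref{E:contact} gives $R(\rho_j)\leq2\rho_j^{2-n}\ee_0$ at $x_l$. Quietness then gives $\int_{C_{400\rho_j}}|Y(x-x_l)|^2\,d\nu\leq C\eta'\rho_j^2\ee_0$. Taking differences, $\int_{C_{400\rho_j}}|Y_\Pi|^2\,d\nu\leq\eps\ee_0$ for some positive $\eps=o(1)$.

Next we show that
\begin{equation}\label{E:quartic}
\int_{C_{200\rho_j}}|\xi|^4\,d\nu=o(1)\ee_0.
\end{equation}
Fix a small $\lambda$ and put $\vartheta=\lambda^{4n}$. Among the numbers $\tau=\vartheta^{2l}$, $1\leq l\leq\vartheta^{-4}+1$, choose one for which the band $\{\vartheta\tau<|\xi|\leq\tau/\vartheta\}$ carries at most $\vartheta^4\ee_0$ of the tilt over $B_{400\rho_j}$. Let $\alpha$ be the projection of $(\mathbf 1_{\rm band}|\xi|^2+\eps^{-1/2}|Y_\Pi|^2)\nu$. By Besicovitch's theorem, all $x\in B_{200\rho_j}$ outside a set of $\ee$-measure $C\vartheta^2\ee_0$ satisfy $\alpha(B_r(x))\leq\vartheta^2\ee(B_r(x))$ for every $r\leq\rho_j$.

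For a.e.\ $X$ over such an $x$ with $|\xi(X)|\geq\lambda$, there is a largest $r\leq\rho_j$ with $\ee(B_r(x))=\tau^2r^n$. By \eqref{E:morrey}, $r<\rho_j/10$. Thus $\ee(B_{10r}(x))\leq C\tau^2r^n$ and $\nu(C_{10r}(x))\leq Cr^n$. Treating the slopes below, in and above the band separately, we get
\[
\int_{C_{2r}(x)}|\xi|\,d\nu\leq C\vartheta\tau r^n,\qquad\text{while}\qquad\int_{C_{10r}(x)}|Y_\Pi|^2\,d\nu=o(1)r^n.
\]
Rescale by $r$ about any $X'\in C_r(x)$, and let $\eps,h\to0$. The first variations tend to zero. Any limit is a stationary integral varifold whose tangent planes contain the limit of $D\Psi(\Pi)$, so it is invariant in those directions. By \eqref{E:inner}, any limit of the rescaled measures $m$ is also invariant along $\Pi$. Put $\ell=\lambda^{-3n}\tau r$, and note that $\ell/r$ takes finitely many values. We conclude that $\int_{\BB_{4\ell}(X')}|\xi|^2\,d\nu$, and the numbers $m(B_\ell(x'))$ for $x'\in B_{2r}(x)$, are at most
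\[
C(\ell/r)^{n-2}\tau^2r^n+o(1)r^n\leq\lambda^{4n}\ell^n.
\]
So Lemma \ref{lem:pair} applies. It shows that the $\rho_j$-dense points of $C_r(x)$ with $|\xi|\geq\lambda$ carry tilt at most $C\lambda\,\ee(B_r(x))$. Sum over a Besicovitch subfamily of these balls. The points which are not dense have measure at most $Ch^{1/2}\ee_0$. Hence the integral in \eqref{E:quartic} is at most $C\lambda\ee_0$, which proves \eqref{E:quartic}.

By \eqref{E:count} and quietness, $|\sigma|(B_{100\rho_j})=o(1)\ee(B_{\rho_{j-1}/2})$. On $B_{100\rho_j}$ the measures $\ee$, $3m$ and $\frac32e$ therefore agree up to an error of this total variation. In particular $D=(1+o(1))A$ on $[\rho_{j-1},100\rho_j]$. By \eqref{E:Adot} and quietness, $A$ is constant on this interval up to a factor $1+o(1)$. This proves \eqref{E:flat1} and \eqref{E:flat2}.

\textbf{Step 5: At a flat scale the tilt lies near finitely many heights.} Keep $j$ flat at $0$. Let $\rho=\rho_0e^s\in[\rho_{j-1},\rho_j]$, with $s\geq(\log L)^3$. Call $X\in C_\rho$ \emph{$\gamma$-tame} if it is $\rho$-dense and $\ee(B_r(x))\leq\gamma^2r^{n-2}$ for all $r\leq4\rho$. Call it \emph{tame} if this holds with $\gamma=\gamma_0:=C_1\sqrt{\mathsf E}$, where $C_1$ is a large constant. We first show:
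\begin{equation}\label{E:tame}
\text{the points of $C_\rho$ which are not tame carry tilt }o(1)\mathsf E\rho^{n-2}.
\end{equation}
For $n=2$ this follows from \eqref{E:flat2}. For $n\geq3$, let $\chi$ be a cut-off in the $\Pi^\perp$ variables between radii $10\rho$ and $20\rho$. Let $\bar\ee$ be the projection of $\chi\ee$ to $\Pi\cap B_{20\rho}$. Apply \eqref{E:inner} with $\psi=\chi\psi_0$, where $\psi_0:\Pi\to\Pi$, and use \eqref{E:flat1} to replace $3m$ by $\ee$. After rescaling and division by $\mathsf E$, we get $D\bar\ee=\dv X+f$ with $\|X\|+\|f\|=o(1)$. By Lemma \ref{lem:allard}, on $\Pi\cap B_{10\rho}$ the measure $\bar\ee$ is within $o(1)\mathsf E\rho^{n-2}$, in total variation, of a constant $\leq C\mathsf E$. Now $\ee(B_r(x))$ is at most the $\bar\ee$-measure of the projected ball. Besicovitch's theorem in $\Pi$ gives \eqref{E:tame}.

Let $X$ be $\gamma$-tame, with $\gamma_0\leq\gamma\leq\max\{\gamma_0,h\}$. Put $\delta=s^2\gamma$, and let $f$ be a cut-off between $B^k_\delta(z)$ and $B^k_{2\delta}(z)$. Then $a_f(x,\delta)\geq c$. For $\delta\leq r\leq\rho$, the right-hand side of \eqref{E:avg} is at most $C(\gamma/\delta+\gamma^2/r^2)\leq Cs^{-2}$, and $\log(\rho/\delta)\leq2s$. So $a_f(x,\rho)\geq c/2$. The kernel of $a_f(x,\rho)$ and the normalised kernel of $\beta_\rho$ differ by a divergence. One more use of \eqref{E:inner} gives
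\begin{equation}\label{E:heavy}
\beta_\rho\big(B^k_{2s^2\gamma}(z)\big)\geq c_0,
\end{equation}
with $c_0$ independent of $C_1$.

By Vitali's lemma and \eqref{E:flat2}, the set of $x\in B_\rho$ with $\ee(B_r(x))>\gamma^2r^{n-2}$ for some $r\leq4\rho$ has volume at most $C\rho^n\mathsf E/\gamma^2$. Since $\pi_\#\nu\leq Q\,dx+\ee$, the points which are not $\gamma$-tame contribute at most $C\mathsf E/\gamma^2$ to $\beta_\rho$. Take $C_1$ so large that this is less than $c_0$ for $\gamma=\gamma_0$. Then every ball in \eqref{E:heavy} contains the height of a tame point.

Let $\mathcal Z$ be a maximal $4s^2\gamma_0$-separated set of heights of tame points. By \eqref{E:heavy} it has at most $N_0=C/c_0$ elements. A $\gamma$-tame point has $\dist(z,\mathcal Z)\leq6s^2\gamma$, and every point has $\dist(z,\mathcal Z)\leq2h$. Summing over $O(\log L)$ dyadic values of $\gamma$ gives
\begin{equation}\label{E:moment}
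\int\dist(z,\mathcal Z)^2\,d\beta_\rho\leq s^5\mathsf E.
\end{equation}
Finally, use \eqref{E:flux} with $v=\sum_{z'\in\mathcal Z}D\Gamma_\delta(z-z')$ and $\delta=2s^2\gamma_0$. By \eqref{E:tame}, $G\geq c\,\mathsf E/s^4$. Integrating over $[\rho_{j-1},\rho_j]$ and using quietness, we get
\begin{equation}\label{E:ER}
\mathsf E\leq Cs^4R(\rho).
\end{equation}

\textbf{Step 6: Almost monotonicity of the planar frequency.} Put $c_1=22^{-N_0^2-2}$, where we take $N_0$ to be an integer. For $L^{c_1/2}\leq J\leq\sqrt L$, let $\CC_J$ be the set of points of $\CC$ at which at least $\eta J$ of the indices $1,\dots,J$ are not flat. We claim that $\CC=\bigcup_J\CC_J$ if $\eta$ is small.

Suppose $x_0\in\CC$ lies in no $\CC_J$. Regard all quantities as functions of $s=\log(\rho/\rho_0)$. Call $s$ flat if $\rho\in[\rho_{j-1},\rho_j]$ with $j$ flat. For $L^{c_1}\leq s\leq\sqrt L$, the part of $[0,s]$ which is not flat has measure at most $2\eta s$. Choose a flat $s_0\in[L^{c_1},2L^{c_1}]$, and let $\mathcal Z$ be the set from Step 5 at that scale. Put
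\[
s_{l+1}=s_l^{22},\qquad\Delta_l=s_l^{10}R(s_l)^{1/2}.
\]
For some $l\leq N_0^2$, no distance between points of $\mathcal Z$ lies in $(\Delta_l,\Delta_{l+1}]$. Then $s_{l+1}\leq\sqrt L$, and $\mathcal Z$ splits into groups of diameter at most $\Delta_l$ which are more than $\Delta_{l+1}$ apart. Choose one point from each group. Let $d$ be the distance to the chosen points, and $H=\int d^2\,d\beta_\rho$. By \eqref{E:moment}, \eqref{E:ER} and \eqref{E:Hdot},
\[
\sqrt{H(s)}\leq\Upsilon(s):=C\Delta_l+\int_{s_0}^s\sqrt G.
\]
The integral is at most $\sqrt{sR(s)}$. Hence $\Upsilon(s_l)\leq C\Delta_l$ and $\Upsilon(s_{l+1})\leq C\Delta_{l+1}/s_l$.

Let $s\in[s_l,s_{l+1}]$ be flat. By \eqref{E:heavy} and \eqref{E:ER}, each tame point has $d\leq C\Upsilon+Cs^4\sqrt R\leq\Delta_{l+1}/8$. Let $v(z)$ be $z$ minus the nearest chosen point, cut off between $d=\Delta_{l+1}/8$ and $d=\Delta_{l+1}/4$. Then $|v|\leq d$, $|Dv|\leq C$, and $Dv$ is the identity at tame points. By \eqref{E:flux}, \eqref{E:tame}, \eqref{E:flat2} and \eqref{E:contact},
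\[
b:=\Upsilon\sqrt G/R\geq1-\eta\qquad\text{at flat }s.
\]
The quotient $\mathcal N=R/\Upsilon^2$ serves as the planar frequency relative to the chosen planes. Since $\dot R=2G$ and $\dot\Upsilon=\sqrt G$,
\[
\frac d{ds}\frac1{\mathcal N}=2b(1-b),\qquad\frac d{ds}\log R=2b^2\mathcal N.
\]
The first derivative is at most $2\eta$ at flat $s$, and at most $\frac12$ always. Also $1/\mathcal N(s_l)\leq Cs_l^{20}$. Hence $\mathcal N\geq1/(4\eta s)$ on $[s_l^{21},s_l^{22}]$. Integrating the second identity over the flat part of this interval gives
\[
3q\log L\geq\log\frac{R(s_{l+1})}{R(s_l)}\geq\frac c\eta\log s_l\geq\frac{cc_1}\eta\log L.
\]
We fix $\eta$ so small that this is false. The claim follows.

\textbf{Step 7: Counting.} At each point of $\CC$, the function $\log R$ increases by $O(\log L)$ in total. So the conditions of quietness which involve $\eta'$ fail for at most $C(\eta')\log L$ indices. By \eqref{E:morrey} and \eqref{E:contact},
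\[
\sum_{j=2}^J\log\frac{\ee(B_{\rho_{j+1}})}{\ee(B_{\rho_{j-2}})}\leq4nJ\log\Lambda.
\]
Given $\Lambda$, we can thus fix $\Lambda'$ so that at most $\eta J/4$ of the first $J$ indices are not quiet.

Split $\CC_J$ into at most $3^J$ classes, according to whether each index is flat, quiet but not flat, or not quiet. In one class, let $n_j$ be the largest size of a $\rho_j$-separated subset. In the three cases we have, respectively,
\[
n_{j-1}\leq C\Lambda^{n-2}n_j,\qquad n_{j-1}\leq C\Lambda^{n-3}n_j,\qquad n_{j-1}\leq C\Lambda^nn_j.
\]
The last two follow from the definitions. For the first, let $x,x'$ be points of the class with $|x-x'|<\rho_j$. By \eqref{E:flat2} at $x'$ we have $\ee(B_{\rho_{j-1}}(x'))\geq c\Lambda^{2-n}\ee(B_{2\rho_j}(x))$, and for separated $x'$ these balls have bounded overlap.

By \eqref{E:contact}, $n_J\leq CL^qh^{-2}\rho_J^{2-n}\omega(2B^i)$. By \eqref{E:morrey}, the $h$-neighbourhood of the class has $|\sigma|$-measure at most $Cn_0L^qh^2\rho_0^{n-2}$. At least $3\eta J/4$ indices are quiet but not flat. Therefore
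\[
|\sigma|(B_h(\CC_J))\leq CL^{2q}\big(3C\Lambda^{-\eta/4}\big)^J\omega(2B^i).
\]
Fix $\Lambda$ so that the bracket is at most $\frac12$, and sum over $J\geq L^{c_1/2}$. This gives \eqref{E:goal2} and completes the proof of Theorem \ref{thm:signed}. \qed

\begin{corollary}\label{cor:signed}
Under the hypotheses of Lemma \ref{lem:flow}, for $0\leq\zeta\in C^1_c(\PP_1)$,
\[
\int\zeta\,d\sigma\leq C\big(\kappa+|\log h|^{-7}\big)h^2\|\zeta\|_{C^1}.
\]
\end{corollary}

\begin{proof}
Put $h_t^2=h^2+\int_{C_8}|\bu|^2\,d\nu_t$, so that $\int_{-1}^1h_t^2\,dt\leq Ch^2$. When $h_t\leq\sqrt h$, apply Theorem \ref{thm:signed} with $h_t$ in place of $h$. The other times have measure at most $Ch$. For them use $\sigma_t\leq2m_t$ and Lemma \ref{lem:flow}(b).
\end{proof}

\section{Unique Continuation via a Moving Center Manifold}\label{sec:cm}

We now prove Theorem \ref{thm:B}. Take $(X_0,t_0)=0$, and use Cartesian coordinates $(x,y)$ in which the tangent plane is $\{y=0\}$. Fix constants $\eps_2\ll\eps_1\ll\eps_0\ll1$. After rescaling and restricting to $|y|<1$, we may assume the following. Over $\PP_4$ the support lies in $|y|\leq\eps_2$, and $\mu_t$ is weakly as close as we wish to $Q$ times the plane, uniformly in $t$. Over $\PP_r$, $r\leq1$, the set $\{\theta\neq Q\}$ has measure at most $\eps_2r^{n+2}$.

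\subsection{Construction of a center manifold}

By a \emph{solution} we mean a smooth solution of graphical mean curvature flow, $\partial_t\varphi=g^{ij}(D\varphi)\partial_{ij}\varphi$, with small gradient. We use three standard consequences of linear parabolic estimates. Each is stated at unit scale and holds on a smaller cylinder.
\begin{enumerate}
\item[(S1)] All derivatives of a solution are bounded by constants times $\sup|D\varphi|$.
\item[(S2)] The difference of two solutions is bounded in every $C^j$ by a constant times its $L^2$ norm.
\item[(S3)] If a function is small in $C^4$ and solves the equation with an error of small $C^2$ norm $\eps$, then it is within $C\eps$ of a solution. (Use the contraction principle.)
\end{enumerate}

An \emph{$h$-fit} on $\PP_r(P)$ is a solution with $|D\varphi|\leq\eps_0$ such that $|y-\varphi|\leq h$ on the support over $\PP_r(P)$. The cylinder \emph{has multiplicity $Q$} if, at each of its times, the Cartesian average $a_1$ at its centre and radius $r/100$ is within $\frac18$ of $Q$. If both hold and $h/r$ is small, then Lemma \ref{lem:flow} applies at scale $r/100$, in a $C\eps_0$-chart over the graph of $\varphi$, with $F=0$. By part (b), concentric cylinders of comparable radius at most $r/20$ then also have multiplicity $Q$.

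\textbf{Step 1: Balancing a fit.}

\begin{lemma}\label{lem:fit}
There is $\vartheta\in(0,\frac1{100})$ such that the following holds. Let $\varphi$ be an $h$-fit on a cylinder $\PP_1$ of multiplicity $Q$, with $h$ small. Then there is a solution $\hat\varphi$ on $\PP_\vartheta$ with $\|\hat\varphi-\varphi\|_{C^{30}}\leq Ch$ and
\begin{equation}\label{E:bal}
\Big|\int\zeta\cdot(y-\hat\varphi)\,d\mu\Big|\leq Ch^2\|\zeta\|_{C^{10}}\qquad\text{for }\zeta\in C^\infty_c(\PP_\vartheta;\R^k).
\end{equation}
Given $\eps>0$, if $h$ and the measure of $\{\theta\neq Q\}$ over $\PP_1$ are small enough, then $|y-\hat\varphi|\leq\eps h$ on the support over $\PP_{\vartheta^2}$.
\end{lemma}

\begin{proof}
Work in the chart of $\varphi$, and put $\bar z=Q^{-1}\pi_\#(z\nu)$. Let $\zeta=\zeta(x,t)$, and write $\approx$ for equality up to $Ch^2\|\zeta\|_{C^2}$. By Lemma \ref{lem:flow}(a), \eqref{E:brakke} and \eqref{E:inner},
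\[
\int\big(z^a\partial_t\zeta_a+\zeta_a\nabla z^a\cdot\bv\big)\,d\nu\approx0,\qquad\int\big(z^a\partial_if+f\xi_i^a\big)\,d\nu=O(h^2\|f\|_{C^1}).
\]
Use the first variation formula to remove $\mathbf H$ from the first relation. Its second term becomes linear in $(\zeta,D\zeta)$, with coefficients which are smooth in $(x,z,S,t)$ and vanish when $z=0$ and $S=T$. Such a coefficient is linear in $(z,\xi^a_i)$ up to $O(|z|^2+|\xi|^2)$. Remove $\xi_i^a$ by the second relation. We obtain $\langle\mathcal L\bar z,\zeta\rangle\approx0$, where $\mathcal L=\partial_t-g^{ij}\partial_{ij}+\text{lower order terms}$ depends only on the chart. The same calculation for a smooth normal graph shows that $\mathcal L$ is the linearisation of mean curvature flow at $\varphi$.

Cut off $\mathcal L\bar z$, extend the coefficients of $\mathcal L$, and solve the forward equation with this right-hand side by duality. The result is $O(h^2)$ against $C^{10}$ test functions. Subtracting it from $\bar z$ gives $f_0$ with $\mathcal Lf_0=0$ on a smaller cylinder. By interior regularity, $f_0=O(h)$ in every $C^j$. So the normal graph of $f_0$ moves by mean curvature up to $O(h^2)$, and (S3) gives a solution $\hat\varphi$ within $Ch^2$ of it. On the support, $y-\hat\varphi=B(x,t)(z-f_0)+O(h^2)$ for a smooth invertible matrix $B$. The Cartesian and chart base points differ by $O(h)$, and $|m|=O(h^2)$. This gives \eqref{E:bal}.

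For the last claim, take a sequence along which $h$ and $\mu\{\theta\neq Q\}$ tend to zero. Work now in the chart of $\hat\varphi$, where $|z|\leq Ch$. By \eqref{E:inner}, \eqref{E:brakke} and Lemma \ref{lem:flow}(a), the non-negative measures $\pi_\#((C+z^a/h)\nu)$ satisfy the hypotheses of Lemma \ref{lem:allard} in the variables $(x,t)$. With \eqref{E:bal}, this shows that $h^{-1}\pi_\#(z\nu)\to0$ locally in total variation. On a fibre of $\pi$,
\[
\sum\theta|z|\leq\Big|\sum\theta z\Big|+Ch\Big(|N-Q|+\sum_{\theta\neq Q}\theta\Big).
\]
Both $|N-Q|$ and $|J/w-1|$ have integral $O(h^2)$. Hence $\int|z|\,d\nu=o(h)$ and $\int|z|^2\,d\nu=o(h^2)$. Lemma \ref{lem:flow}(c) completes the proof.
\end{proof}

Two such solutions $\hat\varphi,\hat\varphi'$, from overlapping cylinders with comparable radii and comparable $h$, differ by $O(h^{3/2})$ in every $C^j$ in the interior of the overlap. Indeed, let $f=\hat\varphi-\hat\varphi'$. By Lemma \ref{lem:flow}(a), the squared $L^2$ norm of $f$ on a smaller cylinder is at most $C\int\chi|f|^2\,d\mu+Ch^2\|f\|_{C^1}^2$, where $\chi$ is a cut-off. With (S2), this first gives $f=O(h)$. Then \eqref{E:bal} for both solutions, with $\zeta=\chi f$, gives $\int\chi|f|^2\,d\mu\leq Ch^3$. Use (S2) again.

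\textbf{Step 2: The stopping scale.} Iterate the last claim of Lemma \ref{lem:fit} at the origin. The gradients change by a summable amount, and multiplicity $Q$ passes to each smaller cylinder. By the density hypothesis, we may let $\eps$ tend to zero with the scale. So each $\PP_r(0)$, $r\leq4$, has a $\varpi(r)$-fit, where $\varpi$ is increasing and
\begin{equation}\label{E:decay}
\varpi(r)\leq C\eps_2r^{40},\qquad\varpi(r)=O(r^j)\ \text{ for every }j.
\end{equation}
Call $\PP_r(P')$, with $P'\in\PP_1$ and $r\leq1$, \emph{bad} if it has no $\eps_1r^{20}$-fit. In that case $\eps_1r^{20}<\varpi(r+\|P'\|)$, and in particular $r\ll\eps_1$. Define the $1$-Lipschitz function
\[
\ell(P)=\sup\{(2r-\|P-P'\|)_+:\PP_r(P')\text{ is bad}\},
\]
with $\sup\emptyset=0$. If $\ell(P)=0$, put $r(P)=0$. Otherwise choose a bad $\PP_r(P')$ with $2r-\|P-P'\|\geq\ell(P)/2$, and put $r(P)=r$. Then $\ell(P)\leq4r(P)$ and $\PP_r(P')\subset\PP_{3r}(P)$. By \eqref{E:decay}, $r(P)\leq\|P\|$, and then $r(P)=O(\|P\|^j)$ for every $j$.

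\textbf{Step 3: Gluing.}

\begin{prop}[Center Manifold]\label{prop:cm}
Near the origin there is a moving graph $M_t$, with a chart close to the identity in $C^4$ in which $g^{ij}x^j=x^i$, such that in this chart:
\begin{enumerate}
\item[(i)] $|F(P)|\leq r(P)^{26}$;
\item[(ii)] if $r(P)>0$, some support point over $\PP_{4r(P)}(P)$ has $|z|\geq r(P)^{22}$;
\item[(iii)] $r(P)$, and $|z|$ on the support over $P$, are $O(\|P\|^j)$ for every $j$;
\item[(iv)] the second condition in \eqref{E:hyp} holds about $P$ at every small scale $\lambda>r(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Every $\PP_r(P)$ with $\ell(P)\leq r\leq1$ has an $\eps_1r^{20}$-fit; for $r$ comparable to $1$ we take the zero function. Descending through the scales, we see that all these cylinders have multiplicity $Q$. Lemma \ref{lem:fit} gives solutions $\hat\varphi_{P,r}$ on $\PP_{\vartheta r}(P)$. For comparable $r,r'$, on $\PP_{\vartheta r/2}(P)\cap\PP_{\vartheta r'/2}(P')$ we have
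\begin{equation}\label{E:compat}
|\partial^\alpha(\hat\varphi_{P,r}-\hat\varphi_{P',r'})|\leq C\eps_1^{3/2}r^{29-|\alpha|}\qquad(|\alpha|\leq20),
\end{equation}
where time derivatives count twice. Summing over dyadic scales bounds all these solutions by $C\eps_1$ in $C^{10}$.

Let $\ell_\eps=\max\{\ell,\eps\}$. Take a Whitney cover of $\PP_{1/2}$ by cylinders $\PP_{c\ell_\eps(P_i)}(P_i)$, and glue the functions $\hat\varphi_{P_i,\ell_\eps(P_i)}$ by a partition of unity. By \eqref{E:compat} the result is bounded by $C\eps_1$ in $C^{10}$. Let $\wp$ be a $C^9$ limit as $\eps\to0$, and let $M_t$ be its graph. By \eqref{E:compat} again,
\[
|F|\leq C\eps_1^{3/2}\ell^{27},\qquad|\wp-\hat\varphi_{P,r}|\leq C\eps_1^{3/2}r^{29}\ \text{ on }\PP_{\vartheta r/2}(P)\ \text{ for small }r\geq\ell(P).
\]
In particular $|y-\wp|\leq C\ell^{20}$ on the support. This gives (i) and (iii).

Let $\PP_r(P')$ be the bad cylinder which defines $r=r(P)$. The second bound, at radius $6r/\vartheta$, puts $\wp$ within $\frac12\eps_1r^{20}$ of a solution of gradient at most $\eps_0$ on $\PP_r(P')$. Since this cylinder is bad, some support point over it has $|y-\wp|\geq\frac12\eps_1r^{20}$. This gives (ii).

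Finally, parametrise $M_t$ by its exponential map at $(0,\wp(0,t))$. Gauss's lemma gives $g^{ij}x^j=x^i$. The change of variables is close to the identity, so (i)--(iv) hold in the new chart.
\end{proof}

\subsection{Frequency relative to the center manifold}

From now on we use the chart of Proposition \ref{prop:cm}. We say that $\mathrm S(R,L)$ holds if $r\leq e^{-L}$ on
\[
B_R\times(-R^2L^{-3/2},R^2L^{-3/2}),
\]
and $|z|\leq e^{-L}$ on the support over this set.

\begin{prop}\label{prop:improve}
There is $C_2$ such that, if $R\leq1/C_2$ and $L\geq C_2\log(1/R)$, then $\mathrm S(R,L)$ implies $\mathrm S((1-4L^{-1/8})R,L^{3/2})$.
\end{prop}

\begin{proof}
\textbf{Step 1: The weight.} Put $\tau=L^2$, $\delta=L^{-1/8}$ and $R_1=(1-\delta)R$. For $t<0$ with $s:=\log(T_0/|t|)>-\frac12$, define
\[
\psi(s)=\tau\big(2s-\log(1+s)\big),\qquad W=\exp\Big(\psi(s)-\frac{|x|^2}{4|t|}\Big),\qquad\lambda^2=\frac{|t|}{\tau(1+s)}.
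\]
Choose $T_0$ so that $\max4|t|\psi=R_1^2$. The maximum is attained at a time $-t_*$ for which $s$ is an absolute constant. Both $T_0$ and $t_*$ are comparable to $R^2/\tau$.

On a set $\{W\geq c\}$, the derivatives of $\log W$ are bounded at the parabolic scale $\lambda$, and $\|P\|\leq CRe^{-s/3}$. Also $\lambda\geq e^{-L/20-s}$. Let $h(P)$ be the supremum of $|z|$ on the support over $\PP_\lambda(P)$, and let $\tilde h(P)$ be the supremum over $\PP_{100\lambda}(P)$. By $\mathrm S(R,L)$ and Proposition \ref{prop:cm}, on this set
\begin{equation}\label{E:small}
r+\tilde h\leq e^{-L/2-4s}\leq\lambda^3,\qquad\sup_{\PP_{20\lambda}(P)}|F|\leq e^{-L}\tilde h(P).
\end{equation}
Moreover $\tilde h(P)^2$ is at most $C$ times the mean of $h^2$ over $\PP_{200\lambda}(P)$. So we may replace $\tilde h$ by $h$ in the integrals below, at the cost of decreasing $c$. The part of such an integral over $\{c\leq W\leq C\}$ is bounded, by \eqref{E:small}. All integrals converge at $t=0$, by Proposition \ref{prop:cm}(iii).

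Rescale by $\lambda$ about a point of this set. After a rigid motion and a linear change of $x$, our chart becomes a $C\lambda$-chart. So Lemma \ref{lem:flow} and Corollary \ref{cor:signed} apply, with $\tilde h/\lambda$ in place of $h$. In particular, at scale $\lambda$, the means of $e$ and $|m|$ are at most $C\lambda^{-2}\tilde h^2$. The means of $|\bu|^2\nu$ and $\mathcal D$ are at most $C\lambda^{-4}\tilde h^2$.

\textbf{Step 2: The frequency inequality.} Put
\begin{gather*}
V=\frac x{2|t|},\qquad\mathbf q=\bu+Y(V),\qquad Z=z^a\nabla z^a,\\
N=\psi'+1-\frac n2,\qquad\beta=\frac N{2|t|}.
\end{gather*}
Then $|Z|=|z|$ and $N>1$. Direct calculation gives $D_xW=-VW$ and
\begin{equation}\label{E:weight}
\partial_tW-\dv_x(VW)=\frac{N-1}{|t|}W,\qquad\partial_t(\beta W)-\dv_x(\beta VW)=\Big(\frac{\psi''}{2t^2}+2\beta^2\Big)W.
\end{equation}
Since $g^{ij}x^j=x^i$, we also have $\nabla W=-WV^i\partial_i+O(W|V||z|)$.

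Let $\chi$ be a smooth function of $W$ with values in $[0,1]$, equal to $0$ for $W\leq1$ and to $1$ for $W\geq2$. We include the factor $\chi$ in every test function and every integral in this step, without writing it. We use $\simeq$ and $\preceq$ for equality and inequality up to
\[
\mathcal E=C+C\int_{\{W\geq1\}}W\lambda^{-4}\big(\lambda+(L+s)^{-7}\big)h^2\,dx\,dt,
\]
in which no factor $\chi$ is included.

First, take \eqref{E:brakke} with $W$ and subtract \eqref{E:inner} with $VW$, integrated in time. The term $Q\,dx\,dt$ of $\pi_\#\nu$ integrates to zero against $\partial_t(\chi W)-\dv_x(\chi VW)$. Dropping $\mathcal D\geq0$, we find
\begin{equation}\label{E:one}
\int W|\mathbf q|^2\,d\nu\preceq\int\frac{N-1}{|t|}W\,dm+\int\frac W{2|t|}\,de=\int\beta W\,de+\int\frac{N-1}{2|t|}W\,d\sigma.
\end{equation}
Second, \eqref{E:outer} with $v=\beta Wz$ gives
\begin{equation}\label{E:two}
\int\beta W\,de+\int\beta WZ\cdot\mathbf q\,d\nu\simeq0.
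\end{equation}
Third, take \eqref{E:brakke} with $\frac12\beta W|z|^2$ and subtract \eqref{E:inner} with $\frac12\beta VW|z|^2$. By \eqref{E:weight},
\begin{equation}\label{E:three}
\int W\Big(\Big(\frac{\psi''}{4t^2}+\beta^2\Big)|z|^2+\beta Z\cdot\mathbf q\Big)\,d\nu\simeq0.
\end{equation}

Let us check the omitted terms. We have $|V|\leq C\lambda^{-1}$ and $\beta\leq C\lambda^{-2}$. The errors in \eqref{E:alg}--\eqref{E:brakke} are bounded pointwise by
\[
CW\big(|\bu|+\lambda^{-1}|\xi|+\lambda^{-2}\tilde h\big)\big(|\xi|+\lambda^{-1}\tilde h\big),
\]
whose local mean is at most $CW\lambda^{-3}\tilde h^2$. The other terms omitted from \eqref{E:three}, including that with $\mathcal D$, have local mean at most $CW\lambda^{-6}\tilde h^4$, which is smaller. Terms in which $\chi$ is differentiated lie in $\{1\leq W\leq2\}$ and have local mean at most $C\lambda^{-4}\tilde h^2$. All these are bounded by $\mathcal E$.

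The last integral in \eqref{E:one} is at most $\mathcal E$, by Corollary \ref{cor:signed} and a partition of unity at scale $\lambda$. Adding \eqref{E:one}--\eqref{E:three} therefore gives
\begin{equation}\label{E:carleman}
\int W\Big(|\mathbf q+\beta Z|^2+\frac{\psi''}{4t^2}|z|^2\Big)\,d\nu\leq C\mathcal E.
\end{equation}

\textbf{Step 3: Absorbing the errors.} We have $\psi''/t^2=\lambda^{-4}\tau^{-1}(1+s)^{-4}$ and
\[
\tau(1+s)^4\big(\lambda+(L+s)^{-7}\big)\leq C(R+L^{-1}).
\]
Put $\mathcal I=\int_{\{W\geq1\}}W\psi''t^{-2}h^2\,dx\,dt<\infty$. By Lemma \ref{lem:flow}(c), \eqref{E:small} and \eqref{E:carleman},
\[
\mathcal I\leq C+C(R+L^{-1}+e^{-2L})\,\mathcal I.
\]
Hence $\mathcal I\leq C$. Consequently, if $P=(x,-t_*)$ and $W(P)\geq1$, then
\begin{equation}\label{E:slice}
W(P)|z|^2\leq C\tau\lambda^{-n}\leq e^L\qquad\text{on the support over }\PP_{\lambda/4}(P).
\end{equation}
At this time, $\log W=(R_1^2-|x|^2)/4t_*\geq c\tau(R_1-|x|)/R$.

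\textbf{Step 4: Propagation forward in time.} Put $b=c'\delta\tau/R$, with $c'$ small, and
\[
W_1=\exp\Big(b\big(R_1-(|x|^2+\delta^2R^2)^{1/2}\big)-C_3b^2(t+t_*)\Big).
\]
The set $\Omega=\{W_1\geq1,\ t\geq-t_*\}$ lies in $\{|x|\leq R_1,\ |t|\leq CR^2L^{-15/8}\}$, where $\mathrm S(R,L)$ applies. On $\Omega$ we have $W_1(x,t)\leq W(x,-t_*)$. Note that $b\geq1/(\delta R)$. For a large constant $C_3$, \eqref{E:sub} shows that $f=W_1|z|^2$ satisfies
\[
\square_Sf\leq W_1(-b^2|z|^2+C|F|^2)\qquad\text{for every plane }S.
\]
We claim that $f\leq e^{2L}$ on the support over $\Omega$. Otherwise, let the maximum $f_0>e^{2L}$ be attained at $(X_1,t_1)$, over $P$. By \eqref{E:slice}, $t_1\geq-t_*+\lambda(-t_*)^2/16$, and also $W_1(P)>e^{2L}$. Since $r(P)\leq e^{-L}$, the cylinder $\PP_{4r(P)}(P)$ lies in $\Omega$, and $W_1$ varies on it by a factor at most $2$. By maximality and Proposition \ref{prop:cm}(i)--(ii), $|F(P)|\leq2|z(X_1,t_1)|$. So $\square_Sf<0$ near $(X_1,t_1)$, for all $S$. For small $\eps$, the function
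\[
f_\eps=\big(f-f_0+\eps-|X-X_1|^4-|t-t_1|^2\big)_+^3
\]
vanishes on the support outside a small neighbourhood of $(X_1,t_1)$, once localised. It has $\square_Sf_\eps<0$ wherever it is positive on the support. This contradicts Brakke's inequality, which gives $\int\square_Sf_\eps\,d\mu\geq0$. The claim follows.

For $|x|\leq(1-3\delta)R$ and $|t|\leq t_*$, if $c'$ is small,
\[
\log W_1\geq b\delta R-2C_3b^2t_*\geq cL^{7/4}.
\]
Thus $|z|\leq\exp(-22L^{3/2})$ on the support over this set. Since $r\leq e^{-L}$, Proposition \ref{prop:cm}(ii) gives $r\leq\exp(-L^{3/2})$ for $|x|\leq(1-4\delta)R$ and $|t|\leq t_*/2$. Finally $t_*/2\geq R^2L^{-9/4}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:cm}(iii), $\mathrm S(R_0,L_0)$ holds for small $R_0$ and $L_0=2C_2\log(1/R_0)$. Put $L_{j+1}=L_j^{3/2}$ and $R_{j+1}=(1-4L_j^{-1/8})R_j$. For small $R_0$, every $R_j$ is at least $R_0/2$. By Proposition \ref{prop:improve}, $\mathrm S(R_j,L_j)$ holds for all $j$. Hence, for $x\in B_{R_0/4}$ and small $\rho$,
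\[
|z|+|F|\leq\exp(-\rho^{-1/2})\qquad\text{over }\PP_\rho(x,0).
\]
In particular $\spt\mu_0\subset M_0$ near the origin. Lemma \ref{lem:flow}(b), applied at scales tending to zero, gives $m_0=0$ there. So $\mu_0=Q\Hn\llcorner M_0$ near the origin.

It remains to see that $M_0$ is $C^\infty$ there. By interpolation, $F=O(\rho^j)$ in $C^2$ on these cylinders, for every $j$. By (S3) there are solutions $\varphi_\rho$, on comparable cylinders, with $\varphi_\rho-\wp=O(\rho^j)$ for every $j$. Apply (S2) to $\varphi_\rho-\varphi_{\rho/2}$ and sum over dyadic scales. This bounds each derivative of $\varphi_\rho$ independently of $\rho$ and $x$. So $\wp(\cdot,0)$ is approximated by polynomials to every order, uniformly near $0$. By Campanato's criterion it is smooth.
\end{proof}

\appendix

\section{Failure of Space-Time Regularity}\label{app}

We prove Theorem \ref{thm:C} by a nonlinear version of Tychonoff's example for the heat equation. It suffices to treat $n=k=1$, and then take a product with $\R^{n-1}$ inside $\R^{n+k}$. For a smooth function $f$ on $\R$ with bounded derivatives, define the formal series
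\[
[f](a)=\sum_{j\geq0}\frac{\|f^{(j)}\|_\infty}{(2j)!}\,a^{2j}.
\]
Then $[f']=\partial_a^2[f]$. Since $\binom ji\leq\binom{2j}{2i}$, the series $[f_1f_2]$ is majorised by $[f_1][f_2]$.

Let $K\subset[0,1]$ be a nowhere dense compact set of positive measure. On each component of $(-1,2)\setminus K$ take a positive bump function of Gevrey order $\frac32$. Summing small multiples of these gives $f\geq0$ with $[f](1)<\infty$, which is positive on $(-1,2)\setminus K$ and vanishes to infinite order on $K$. Solve
\[
u_{xx}=(1+u_x^2)u_t,\qquad u(0,t)=f(t),\qquad u_x(0,t)=0
\]
by a formal series $u=\sum_lu_l(t)x^l$. By induction on $l$, the series $\sum_l[u_l](a)x^l$ is majorised by the solution of
\[
U_{xx}=(1+U_x^2)U_{aa},\qquad U(0,a)=[f](a),\qquad U_x(0,a)=0.
\]
This is analytic near $0$ by the Cauchy--Kovalevskaya theorem. Hence $u$ is a smooth solution of curve shortening flow on $(-\eps,\eps)\times\R$, analytic in $x$.

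Each $u_l$ is a polynomial without constant term in $f$ and its derivatives. So $u(\cdot,t)\equiv0$ for $t\in K$, while $u(\cdot,t)$ has isolated zeros for $t\in(-1,2)\setminus K$. Let $\mu_t$ be the sum of the length measures of the $x$-axis and the graph of $u(\cdot,t)$, in the strip $|x|<\eps$. Then $\spt\mu$ contains the plane $\{y=0\}$. For $t\in K$, every point $(x,0,t)$ is also a limit of points of $\spt\mu$ outside this plane. By invariance of domain, $\spt\mu$ is not a $2$-manifold near any such point. \qed

\end{document}
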